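# A sharp quantitative Gibbard–Satterthwaite theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a voting rule on $m\ge3$ alternatives that is $\varepsilon$-far from strategyproof has total manipulation power $\Omega(m^{-12}\varepsilon^2\ln(e/\varepsilon))$, for any number $n$ of voters. For neutral rules the bound is linear in $\varepsilon$. If a rule is far from dictatorships and from two-valued rules, some voter has manipulation power $\Omega(\ln n/n)$. If it is also anonymous, every voter has manipulation power $\Omega(n^{-1/2})$. For fixed $m$, all four orders of magnitude are optimal.

## 1. Introduction

Let $\Omega$ be the set of rankings of $m\ge3$ alternatives. A *rule* is a map $F:\Omega^n\to[m]$. Profiles are uniformly distributed, and the distance between two rules is the probability that they disagree.

The *manipulation power* $M_i(F)$ is the probability that voter $i$, with true ranking $x_i$, strictly prefers $F(x_i',x_{-i})$ to $F(x)$, where $x_i'$ is an independent uniform ranking. Put
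$$M(F)=\sum_iM_i(F),\qquad p_a=\mathbb P(F=a).$$

Let $\operatorname{top}_H(\sigma)$ be the best element of $H$ in the ranking $\sigma$. A *dictatorship* is a rule $\operatorname{top}_H(x_i)$. By the Gibbard–Satterthwaite theorem [G73, S], every strategyproof rule is a dictatorship or takes at most two values. Call $F$ *$\varepsilon$-nontrivial* if it has distance at least $\varepsilon$ from all rules of these two kinds. Such a rule is in particular $\varepsilon$-far from strategyproof.

### Previous results

The best previous bounds that we know of are the following; see also the survey [M20].

- Friedgut, Kalai, Keller and Nisan [FKKN] proved, for $m=3$ and $\varepsilon$-nontrivial $F$, that $M(F)=\Omega(\varepsilon^6)$, and that $M(F)=\Omega(\varepsilon^2)$ if $F$ is neutral. They posed two problems: improve the resulting bound $\max_iM_i=\Omega(1/n)$, and extend the theorem to $m>3$.
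- Isaksson, Kindler and Mossel [IKM] treated neutral rules with $m\ge4$ that are $\varepsilon$-far from all functions of one voter. At least a fraction $\varepsilon^2/(10^4n^3m^{30})$ of profiles can be manipulated by permuting four adjacent alternatives.
- Mossel and Rácz [MR] removed neutrality. Their fraction is $\varepsilon^{15}/(10^{39}n^{67}m^{166})$ for rules $\varepsilon$-far from strategyproof. It is $\varepsilon^5/(10^9n^7m^{46})$ for rules $\varepsilon$-far from all one-voter and two-valued functions.
- Xia and Conitzer [XC] obtained $M_i=\Omega(1/n)$ for fixed $m$, under anonymity and four further axioms.

For $m>3$, the lower bounds on $M(F)$ implied by [IKM, MR] tend to zero with $n$.

### New results

Throughout, $C$ and $\kappa$ denote positive absolute constants, which may change from line to line.

**Theorem 1.** If $F$ has distance $\varepsilon>0$ from the set of strategyproof rules, then
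$$\text{(a)}\quad M(F)\ge\kappa\, m^{-12}\,\varepsilon^2\ln(e/\varepsilon),\qquad\qquad\text{(b)}\quad M(F)\ge\kappa\, m^{-11}\,\varepsilon\,(1-\max_ap_a).$$
In particular, neutral rules satisfy $M(F)\ge\kappa m^{-11}\varepsilon$.

Theorem 1 rests on a structure theorem whose error is linear in $M(F)$. Let $s_{ab}(\sigma)$ be $1$ if $a\succ_\sigma b$ and $-1$ otherwise, and let $x^{ab}=(s_{ab}(x_i))_{i\le n}$.

**Theorem 2.** Let $a$ maximize $p_a$, and put $\xi=Cm^{11}M(F)$. At least one of the following holds.

- **(A)** $F$ is within distance $\xi$ of a dictatorship.
- **(B)** There are increasing functions $h_b:\{\pm1\}^n\to\{0,1\}$, $b\ne a$, such that outside one event of probability at most $\xi$,
$$F(x)=b\iff h_b(x^{ba})=1\qquad\text{for all }b\ne a.$$

**Theorem 3.** For every $m\ge3$ and $\varepsilon>0$ there is $\kappa_{m,\varepsilon}>0$ such that every $\varepsilon$-nontrivial rule satisfies
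$$M(F)\ge\kappa_{m,\varepsilon}\ln\frac1{\max_iM_i(F)}\qquad\text{and}\qquad\max_iM_i(F)\ge\kappa_{m,\varepsilon}\frac{\ln n}{n}.$$

**Theorem 4.** Every anonymous $\varepsilon$-nontrivial rule satisfies $M_i(F)\ge\kappa'_{m,\varepsilon}/\sqrt n$ for all $i$, where $\kappa'_{m,\varepsilon}>0$.

**Corollary 5.** If $F$ is $\varepsilon$-far from strategyproof, then with probability at least $\kappa\varepsilon^2\ln(e/\varepsilon)/(nm^{15})$ some voter can gain by exchanging two adjacent alternatives.

Theorems 1 and 3 settle both problems of [FKKN]. Corollary 5 improves the dependence on each of $\varepsilon$, $n$ and $m$ in the quoted bounds of [IKM, MR], and it uses a smaller class of manipulations. Section 8 shows that Theorem 1 is optimal in $\varepsilon$ and that Theorems 3 and 4 are optimal in $n$. We have not optimized the powers of $m$, and the constant in Theorem 3 comes from a compactness argument.

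**Method and credit.** We do not use a quantitative Arrow theorem. We work with option sets ("menus"), as in Barberà and Peleg [BP]. Lemmas 3.2 and 4.1 are robust linear analogues of Gibbard's decomposition into one-voter and two-alternative schemes [G77]. Conditioning on $x^{ab}$ and using Harris' inequality are ideas from [FKKN]. Section 6 uses the degree splitting of [KKL], and reverse hypercontractivity as in [M12, MR].

## 2. Preliminaries

Unmarked norms are $L^2$ norms. For vector-valued functions, the squared norms of the coordinates are summed. Let $\mathbb E_J$ average over the voters in $J$. The orthogonal Efron–Stein decomposition is $\psi=\sum_S\psi_S$, where
$$\psi_S=\prod_{i\in S}(I-\mathbb E_i)\prod_{i\notin S}\mathbb E_i\,\psi.$$
Write $\psi^{\le D}=\sum_{|S|\le D}\psi_S$ and $\chi_S^{ab}=\prod_{i\in S}s_{ab}(x_i)$.

On $L^2(\Omega)$, let $\Pi_a$ be conditional expectation given the set of alternatives ranked below $a$. Let $\Pi_{ab}$ be conditional expectation given $s_{ab}$. On $\Omega^n$, a superscript $j$ means that the operator acts on voter $j$ only. Without a superscript it acts on all voters. These operators commute with $\psi\mapsto\psi_S$.

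We use two facts about orthogonal projections $A_1,\dots,A_k$. First, if they commute, then
$$\|\psi-A_1\cdots A_k\psi\|^2\le\sum_l\|\psi-A_l\psi\|^2.\tag{1}$$
Second, suppose that their ranges all contain the range of an orthogonal projection $B$, and that $\|A_1\cdots A_k-B\|\le\rho<1$. Then
$$\|\psi-B\psi\|\le(1-\rho)^{-1}\sum_l\|\psi-A_l\psi\|.\tag{2}$$
Indeed, with $A=A_1\cdots A_k$ we have $\psi-B\psi=(\psi-A\psi)+(A-B)(\psi-B\psi)$. The hypothesis of (2) passes to tensor powers, because $A$ is the orthogonal direct sum of an identity and an operator of norm at most $\rho$.

**Lemma 2.1.** For distinct $a,b,c$,
$$\|\psi-\Pi_{ab}\psi\|\le2\|\psi-\Pi_a\psi\|+2\|\psi-\Pi_b\psi\|,\tag{3}$$
$$\|\psi-\mathbb E\psi\|\le6\sum_{d\in\{a,b,c\}}\|\psi-\Pi_d\psi\|.\tag{4}$$
Both inequalities also hold when all the operators act on a single voter $j$.

*Proof.* Take one voter and condition on $a\succ b$. For $c\ne a,b$ put $\alpha_c=1[a\succ c]$ and $\beta_c=1[b\succ c]$. For $T\subseteq[m]\setminus\{a,b\}$,
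$$\Pi_a\prod_{c\in T}\beta_c=\frac{\prod_{c\in T}\alpha_c}{|T|+1},\qquad\Pi_b\prod_{c\in T}(1-\alpha_c)=\frac{\prod_{c\in T}(1-\beta_c)}{|T|+1}.$$
On the range of $\Pi_a$, the operator $\Pi_a\Pi_b$ is self-adjoint. By these identities it is triangular in the basis of monomials in the $\alpha_c$, with eigenvalues $(|T|+1)^{-2}$. The case $b\succ a$ is symmetric. Hence $\|\Pi_a\Pi_b-\Pi_{ab}\|\le1/2$, and (2) gives (3).

Since $\mathbb Es_{ab}s_{ac}=1/3$, we have $\|\Pi_{ab}\Pi_{ac}-\mathbb E\|=1/3$. Now (2) and (3) give (4). ∎

We also need the following computation. Let $y=(s_{ac})_{c\ne a,b}$. The rank $k$ of $a$ in $[m]\setminus\{b\}$ is uniform on $\{1,\dots,m-1\}$, and $\mathbb E[s_{ab}\mid y]=1-2k/m$. Therefore
$$\big|\mathbb E[s_{ab}\mid y]\big|\le1-\frac2m,\qquad\big\|\mathbb E[s_{ab}\mid y]\big\|^2=\frac{m-2}{3m}\le\frac13.\tag{5}$$

We use five known inequalities.

**Harris' inequality [H].** Increasing functions of independent real random variables have nonnegative covariance. Generate the rankings by independent utilities, and reverse the sign of every utility other than those of $a$. It follows that, for fixed $a$, two increasing functions of $(x^{ab})_{b\ne a}$ have nonnegative covariance. So do two decreasing ones.

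**Directed Poincaré inequality (Fei and Ferreira Pinto [FF]).** For $g:\{\pm1\}^n\to\mathbb R$ let $\partial_jg=(g|_{z_j=1}-g|_{z_j=-1})/2$. There is an increasing $g'$ with
$$\|g-g'\|^2\le\sum_j\|\min(\partial_jg,0)\|^2.$$

**Subadditivity of entropy [BLM, Ch. 4].** On a product space, $\operatorname{Ent}\psi\le\sum_i\mathbb E\operatorname{Ent}_i\psi$ for $\psi\ge0$. Here $\operatorname{Ent}\psi=\mathbb E[\psi\ln\psi]-\mathbb E\psi\ln\mathbb E\psi$, and $\operatorname{Ent}_i$ is taken in coordinate $i$.

**Hypercontractivity [O, Ch. 10].** There is $K=K(m)>1$ such that $\|\psi^{\le D}\|^2\le K^D\|\psi\|_{4/3}^2$ on $\Omega^n$.

**Reverse hypercontractivity [B, MORSS].** If $z,z'\in\{\pm1\}^n$ are uniform and $\rho$-correlated, with $0\le\rho<1$, then $\mathbb E\phi(z)\psi(z')\ge\|\phi\|_{1-\rho}\|\psi\|_{1-\rho}$ for $\phi,\psi\ge0$.

The last two are needed only for Theorem 3.

## 3. Menus

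A *menu system* assigns a nonempty set $H_i(x_{-i})\subseteq[m]$ to each $i$ and $x_{-i}$. Put
$$F^i(x)=\operatorname{top}_{H_i(x_{-i})}(x_i),\qquad\delta_i=\mathbb P(F\ne F^i).$$
The *cost* of the system is $\Delta=\sum_i\delta_i$. The system is *binary* if $|H_i|\le2$ always.

Let $f=(f_a)_a$ with $f_a=1[F=a]$, and define $f^i$ from $F^i$ in the same way. Put
$$r^i=f-f^i,\qquad W_S=\sum_{j\in S}\|r^j_S\|^2.$$
Then $\|r^i\|^2=2\delta_i$ and $\sum_SW_S\le2\Delta$. Whether $\operatorname{top}_H(\sigma)=a$ depends only on the set of alternatives below $a$ in $\sigma$. Thus
$$\Pi_a^jf_a^j=f_a^j.\tag{6}$$

**Lemma 3.1.** Every rule has a menu system with $\delta_i\le2mM_i(F)$ for all $i$.

*Proof.* Fix $i$ and $x_{-i}$, and let $\phi=F(\cdot,x_{-i})$. Put $u_b=\mathbb P(\phi(\sigma)=b)$ and $v_b=\mathbb P(b\succ_\sigma\phi(\sigma))$. Then $M(\phi)=\sum_bu_bv_b$. Rankings with $b$ first show that $u_b+v_b\ge1/m$. Hence
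$$\sum_b\min(u_b,v_b)\le2mM(\phi).$$
Let $H=\{b:u_b\ge v_b\}$. If $H$ is empty, the left side equals $1$ and any menu works. Otherwise, $\phi(\sigma)\ne\operatorname{top}_H(\sigma)$ implies that $\phi(\sigma)\notin H$ or that some $b\in H$ is ranked above $\phi(\sigma)$. This has probability at most
$$\sum_{b\notin H}u_b+\sum_{b\in H}v_b=\sum_b\min(u_b,v_b).$$
Average over $x_{-i}$. ∎

Next we show that large menus hardly depend on the other voters. For a three-element set $T$ let $\theta_i^T=1[T\subseteq H_i]$. For $i\in S$ with $|S|\ge2$, put $V_{i,S}=\sum_T\|(\theta_i^T)_{S\setminus i}\|^2$. Let
$$V_i=\sum_T\operatorname{Var}\theta_i^T=\sum_{S\ni i,\ |S|\ge2}V_{i,S}.$$

**Lemma 3.2.** For distinct $i,j\in S$,
$$V_{i,S}\le Cm^5\big(\|r_S^i\|^2+\|r_S^j\|^2\big).\tag{7}$$
Consequently $\sum_iV_i\le Cm^5\Delta$. Moreover, either $F$ is within $\delta_i+2V_i$ of a dictatorship for some $i$, or $F$ has a binary menu system with errors $\tilde\delta_i\le\delta_i+2V_i$ for all $i$.

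*Proof.* Let $T=\{a,b,c\}$. Define a functional on $L^2(\Omega)$ by
$$\Lambda\psi=\mathbb E[\psi\mid a\cdots]-\mathbb E[\psi\mid ba\cdots]-\mathbb E[\psi\mid ca\cdots]+\mathbb E[\psi\mid bca\cdots],$$
where each condition specifies the beginning of the ranking. Then $\Lambda1=0$. The four events are disjoint, so
$$\|\Lambda\|^2=m+2m(m-1)+m(m-1)(m-2)\le m^3.$$
Also $\Lambda1[\operatorname{top}_H=a]=1[T\subseteq H]$. Applying $\Lambda$ in coordinate $i$ therefore gives $(\theta_i^T)_{S\setminus i}=\Lambda_i(f_a^i)_S$.

By (6), $\Pi_a^j$ fixes $\Lambda_i(f_a^j)_S$. Hence
$$\|(I-\Pi_a^j)(\theta_i^T)_{S\setminus i}\|^2\le m^3\|(f_a^i-f_a^j)_S\|^2.$$
The same holds with $b$ or $c$ in place of $a$. Since $\mathbb E_j(\theta_i^T)_{S\setminus i}=0$, inequality (4) gives
$$\|(\theta_i^T)_{S\setminus i}\|^2\le Cm^3\sum_{d\in T}\|(f_d^i-f_d^j)_S\|^2.$$
Summing over $T$ proves (7), because $f^i-f^j=r^j-r^i$. Taking $j$ to be the cyclic successor of $i$ in $S$ gives $\sum_{i\in S}V_{i,S}\le Cm^5W_S$. Hence $\sum_iV_i\le Cm^5\Delta$.

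An indicator differs from its majority value with probability at most twice its variance. So, for fixed $i$, all the $\theta_i^T$ take their majority values outside an event of probability at most $2V_i$.

Suppose that for some $i$ one of these values is $1$. A set of size at least three is the union of its triples, so $H_i$ is constant outside that event. This gives the dictatorship. Otherwise $\mathbb P(|H_i|\ge3)\le2V_i$ for every $i$, and we replace each menu of size at least three by a singleton. ∎

## 4. Binary menus and the proof of Theorem 2

A *flow* is a family $(g_{ab})_{a\ne b}$ of real functions on $\Omega^n$ such that $g_{ab}$ depends only on $x^{ab}$ and $g_{ba}=-g_{ab}$. It is *increasing* if each $g_{ab}$ is increasing in $x^{ab}$. Since $x^{ba}=-x^{ab}$, it suffices to check this for $a<b$.

**Lemma 4.1.** Suppose $F$ has a binary menu system of cost $\Delta$. There is a flow $g$ such that the remainder $R_a=f_a-p_a-\sum_{b\ne a}g_{ab}$ and $g$ satisfy, for every $S$,
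$$\|R_S\|^2\le CmW_S,\qquad\|(g_{ab})_S\|^2\le6(\|f_S\|^2+W_S).\tag{8}$$
In addition,
$$\sum_{a<b}\sum_j\|\min(\partial_jg_{ab},0)\|^2\le C\Delta.\tag{9}$$

*Proof.* For an antisymmetric real array $(\omega_{ab})$, expanding the square gives
$$\Big\|\sum_{a<b}\omega_{ab}s_{ab}\Big\|^2=\frac13\sum_{a<b}\omega_{ab}^2+\frac13\sum_a\Big(\sum_b\omega_{ab}\Big)^2.$$
So the orthogonal projection of $\psi\in L^2(\Omega)$ onto the span of the $s_{ab}$ has a unique expression $\sum_{a<b}\lambda^{ab}(\psi)s_{ab}$, and
$$\sum_{a<b}\lambda^{ab}(\psi)^2\le3\|\psi\|^2.\tag{10}$$
Put $\lambda^{ba}=-\lambda^{ab}$, and let $\lambda_i^{ab}$ act in coordinate $i$.

Let $t_i^{ab}=\frac12\,1[H_i=\{a,b\}]$. Because the menus are binary, $f_a^i-\sum_bt_i^{ab}s_{ab}(x_i)$ does not depend on $x_i$. Fix $S\ne\emptyset$, and for $i\in S$ write $u_i^{ab}=(t_i^{ab})_{S\setminus i}$. Then
$$(f_a^i)_S=\sum_bu_i^{ab}s_{ab}(x_i),\qquad u_i^{ab}=\lambda_i^{ab}(f_a^i)_S=-\lambda_i^{ab}(f_b^i)_S.$$

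*Step 1: $u_i^{ab}$ nearly depends only on $x^{ab}$.* Let $j\in S\setminus i$ and $\psi=(f^i-f^j)_S$. By (6),
$$\|(I-\Pi_a^j)u_i^{ab}\|\le\|\lambda_i^{ab}\psi_a\|,\qquad\|(I-\Pi_b^j)u_i^{ab}\|\le\|\lambda_i^{ab}\psi_b\|.$$
By (3) and (10),
$$\sum_{a<b}\|(I-\Pi_{ab}^j)u_i^{ab}\|^2\le24\|r_S^i-r_S^j\|^2.\tag{11}$$

*Step 2: different voters give nearly the same coefficient.* For $a<b$, define the number $\gamma_{i,S}^{ab}$ by $\Pi_{ab}u_i^{ab}=\gamma_{i,S}^{ab}\chi_{S\setminus i}^{ab}$. We have
$$\lambda_j^{ab}u_i^{ab}-\lambda_i^{ab}u_j^{ab}=\lambda_j^{ab}\lambda_i^{ab}\psi_a,\qquad\big\langle\lambda_j^{ab}\Pi_{ab}^ju_i^{ab},\ \chi_{S\setminus\{i,j\}}^{ab}\big\rangle=\gamma_{i,S}^{ab}.$$
The second identity also holds with $i$ and $j$ exchanged. Hence
$$|\gamma_{i,S}^{ab}-\gamma_{j,S}^{ab}|\le\sqrt3\Big(\|\lambda_i^{ab}\psi_a\|+\|(I-\Pi_{ab}^j)u_i^{ab}\|+\|(I-\Pi_{ab}^i)u_j^{ab}\|\Big).$$
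By (10) and (11),
$$\sum_{a<b}|\gamma_{i,S}^{ab}-\gamma_{j,S}^{ab}|^2\le C\|r_S^i-r_S^j\|^2.\tag{12}$$

*Step 3: the flow.* Choose $i=i(S)\in S$ minimizing $\|r_S^i\|$. Then
$$\sum_{j\in S}\|r_S^i-r_S^j\|^2\le4W_S.\tag{13}$$
Define $g_{ab}$ to have mean zero and components $(g_{ab})_S=s_{ab}(x_i)\Pi_{ab}u_i^{ab}$. This is a flow. We have $R_\emptyset=0$ and
$$(R_a)_S=(r_a^i)_S+\sum_bs_{ab}(x_i)(I-\Pi_{ab})u_i^{ab}.$$
Cauchy–Schwarz, (1), (11) and (13) give the first bound in (8). The second follows from $\|u_i^{ab}\|^2\le3\|f_S^i\|^2$.

Finally, for $a<b$,
$$\partial_jg_{ab}=\sum_{S\ni j}\gamma_{i(S),S}^{ab}\,\chi_{S\setminus j}^{ab},\qquad\Pi_{ab}t_j^{ab}=\sum_{S\ni j}\gamma_{j,S}^{ab}\,\chi_{S\setminus j}^{ab}.$$
By (12) and (13), $\sum_{a<b}\sum_j\|\partial_jg_{ab}-\Pi_{ab}t_j^{ab}\|^2\le C\Delta$. Since $\Pi_{ab}t_j^{ab}\ge0$, this proves (9). ∎

**Proposition 4.2.** If $F$ has a binary menu system of cost $\Delta$, then conclusion (B) holds with $\xi=Cm^5\Delta$.

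*Proof. Step 1: an increasing flow.* By Lemma 4.1, the directed Poincaré inequality and Cauchy–Schwarz, there is an increasing flow $g'$ such that
$$\eta_a:=\Big\|f_a-p_a-\sum_bg'_{ab}\Big\|^2\quad\text{satisfies}\quad\sum_a\eta_a\le Cm\Delta.$$

*Step 2: an integer flow.* Fix $a\ne b$. Let $\Phi=\exp(2\pi\mathrm ig'_{ab})$ and $y=(x^{ac})_{c\ne a,b}$. Since $f_a$ is integer-valued, $\Phi$ is within $2\pi\sqrt{\eta_a}$ in $L^2$ of a function of $y$.

By (5), the functions $\mathbb E[\chi_S^{ab}\mid y]$ are orthogonal with squared norms at most $3^{-|S|}$. Therefore
$$\tfrac23\operatorname{Var}\Phi\le\|\Phi-\mathbb E[\Phi\mid y]\|^2\le4\pi^2\eta_a.$$
By averaging over an independent copy of $\Phi$, there is a real $t$ with $\|\Phi-e^{2\pi\mathrm it}\|^2\le2\operatorname{Var}\Phi$. As $|e^{2\pi\mathrm is}-1|\ge4\operatorname{dist}(s,\mathbb Z)$, we get
$$\mathbb E\operatorname{dist}(g'_{ab}-t,\mathbb Z)^2\le C\eta_a.$$

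For each unordered pair use an order with $\eta_a\le\eta_b$, and set $G_{ab}=\lfloor g'_{ab}-t+\frac12\rfloor$ and $G_{ba}=-G_{ab}$. This is an increasing integer flow with $\operatorname{Var}(G_{ab}-g'_{ab})\le C\min(\eta_a,\eta_b)$.

The integer-valued function $f_a-\sum_bG_{ab}$ thus has variance at most $Cm^2\eta_a$. Let $k_a$ be an integer nearest to its mean. By Chebyshev's inequality,
$$\zeta_a:=\mathbb P\Big(f_a\ne k_a+\sum_bG_{ab}\Big)\quad\text{satisfies}\quad\sum_a\zeta_a\le Cm^3\Delta.$$

*Step 3: pairs that avoid the most frequent winner.* Now let $a$ maximize $p_a$, so that $p_a\ge1/m$. Fix distinct $b,c\ne a$. Let $\nu_{bc}$ be the probability that $G_{bc}$ differs from a fixed integer median. Some integer translate $X$ of $G_{bc}$ satisfies
$$\mathbb P(X\ge1)\ge\nu_{bc}/2,\qquad\mathbb P(X\le0)\ge\nu_{bc}/2.$$
Define $Y$ and $Y'$ by
$$k_b+\sum_dG_{bd}=X+Y,\qquad k_c+\sum_dG_{cd}=(1-X)+Y'.$$
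Both $X$ and $Y$ are increasing in $(x^{bd})_{d\ne b}$. Harris' inequality gives
$$\frac{\nu_{bc}}2\,\mathbb P(Y\ne0)\le\mathbb P(X\ge1,Y\ge1)+\mathbb P(X\le0,Y\le-1)\le\zeta_b,$$
because $X+Y\notin\{0,1\}$ on both events. The same argument at $c$, applied to $1-X$ and $Y'$, gives $\nu_{bc}\mathbb P(Y'\ne0)\le2\zeta_c$.

If $Y=Y'=0$ and the flow represents both $f_b$ and $f_c$ correctly, then $f_b+f_c=1$, so $F\ne a$. Hence $\nu_{bc}\,p_a\le3(\zeta_b+\zeta_c)$, and
$$\sum_{b<c,\ \ b,c\ne a}\nu_{bc}\le3m^2\sum_b\zeta_b\le Cm^5\Delta.$$
So there are integers $k'_b$ such that, outside an event of probability at most $Cm^5\Delta$, we have $f_b=k'_b+G_{ba}$ for all $b\ne a$. Take $h_b=1[k'_b+G_{ba}\ge1]$. ∎

**Proof of Theorem 2.** By Lemmas 3.1 and 3.2, either $F$ is within $Cm^6M(F)$ of a dictatorship, or it has a binary menu system of cost at most $Cm^6M(F)$. In the second case apply Proposition 4.2. ∎

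Whenever (B) holds with error $\xi$, any disjoint sets $B,B'\subseteq[m]\setminus\{a\}$ satisfy
$$\mathbb P(F\in B)\,\mathbb P(F\in B')\le3\xi.\tag{14}$$
To see this, consider the events $\{\max_{b\in B}h_b=1\}$ and $\{\max_{b\in B'}h_b=1\}$. Their probabilities are within $\xi$ of those in (14). Their intersection has probability at most $\xi$, and Harris' inequality applies to them.

## 5. Proof of Theorem 1

Let $\xi=Cm^{11}M(F)$ be as in Theorem 2, and let $L=\ln(e/\varepsilon)$. In case (A) we have $\varepsilon\le\xi$, and both claims follow because $\varepsilon L\le1$. So assume (B).

**Part (b).** Let $b$ be the second most frequent winner. Put $v=1-p_a$ and $q=v-p_b$. The rule that elects $b$ when $h_b=1$ and $a$ otherwise is strategyproof. Hence $\varepsilon\le q+\xi$.

If $p_b\ge v/3$, apply (14) to $\{b\}$ and its complement in $[m]\setminus\{a\}$. Otherwise, split $[m]\setminus\{a\}$ into two sets that each win with probability between $v/3$ and $2v/3$, and apply (14) to those. In either case $vq\le14\xi$. Thus
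$$v\varepsilon\le15\xi,\tag{15}$$
which is (b).

**Part (a).** Constant rules are strategyproof, so $v\ge\varepsilon$ and $\xi\ge\varepsilon^2/15$. Let $C_0$ be a large absolute constant. If $\varepsilon\ge m^{-C_0}$, then $L\le C_0m$ and we are done. We are also done if $\xi\ge\varepsilon^2L$.

So assume $\varepsilon<m^{-C_0}$ and $\xi<\varepsilon^2L$. We choose $C_0$ large enough to guarantee
$$\varepsilon L\le\frac1{4m},\qquad3L^2\varepsilon^{1/42}\le\frac1{64m^2}.$$

Let $b,c$ be the second and third most frequent winners. We have $q\ge\varepsilon/2$, so $p_b,p_c\ge\varepsilon/(2m)$. By (15), $v\le15\varepsilon L$. Therefore
$$\frac{\varepsilon}{4m}\le\mathbb Eh_b,\ \mathbb Eh_c\le16\varepsilon L.$$
By Harris' inequality, $\mathbb P(h_b=h_c=1)\ge\varepsilon^2/(16m^2)$. At most one of $b,c$ wins. After exchanging their names if necessary, the event $Z=\{h_b=1,\ F\ne b\}$ satisfies
$$\mathbb P(Z)\le\xi,\qquad\mathbb P(Z\cap\{h_c=1\})\ge\frac{\varepsilon^2}{32m^2}.\tag{16}$$

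We will show that much of $Z$ lies in fibres of $\Pi_b$ in which $Z$ is sparse. We first claim that
$$\|\Pi_bh\|_7\le\|h\|_3\quad\text{for every nonnegative function }h\text{ of }x^{ca}.\tag{17}$$
For one voter, normalize $h=1+\alpha s_{ca}$ and put $t=\alpha^2\le1$. Then $\Pi_bh=h$ if $b$ lies between $a$ and $c$, and $\Pi_bh=1$ otherwise. So
$$\|\Pi_bh\|_7^7=1+7t+\tfrac{35}3t^2+\tfrac73t^3\le1+7t+14t^2\le(1+3t)^{7/3}=\|h\|_3^7.$$
Since $3\le7$, this tensorizes by Minkowski's integral inequality, which proves (17).

Let $z=\Pi_b1_Z$ and $A=\{z>\varepsilon^{1/36}\}$. By Markov's inequality, $\mathbb P(A)\le\varepsilon^{71/36}L$. By Hölder's inequality and (17),
$$\mathbb P(A\cap\{h_c=1\})=\mathbb E[1_A\Pi_bh_c]\le(\varepsilon^{71/36}L)^{6/7}(16\varepsilon L)^{1/3}\le3L^2\varepsilon^{2+1/42}\le\frac{\varepsilon^2}{64m^2}.$$
With (16), this gives $\mathbb E[z1_{A^c}]=\mathbb P(Z\setminus A)\ge\varepsilon^2/(64m^2)$. Hence
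$$\mathbb E[z\ln(1/z)]\ge\kappa m^{-2}\varepsilon^2L.\tag{18}$$

For an upper bound, put $z_i=\Pi_b^i1_Z$. Its nonzero values are at least $1/m!$, so $z_i\ln(1/z_i)\le2\ln(m!)\,z_i(1-z_i)$. Take the menus of Lemma 3.1. The indicator $h_b(1-f_b^i)$ is fixed by $\Pi_b^i$, and it differs from $1_Z$ with probability at most $\delta_i$. Thus
$$\mathbb E[z_i(1-z_i)]=\|1_Z-z_i\|^2\le\delta_i.$$
Given the set that each voter ranks below $b$, the voters remain independent. Subadditivity of entropy on these fibres yields
$$\mathbb E[z\ln(1/z)]\le\sum_i\mathbb E[z_i\ln(1/z_i)]\le2\ln(m!)\sum_i\delta_i\le4m^3M(F).$$
Together with (18), this proves (a). ∎

## 6. Proof of Theorem 3

Put $\tau=\max_iM_i(F)$. The second assertion follows from the first: either $\tau\ge n^{-1/2}$, or $n\tau\ge M(F)\ge\frac12\kappa_{m,\varepsilon}\ln n$.

Suppose that the first assertion fails for some fixed $m$ and $\varepsilon$. Then there is a sequence of $\varepsilon$-nontrivial rules with $M=o(L)$, where now $L=\ln(1/\tau)$. In this section, asymptotic notation refers to this sequence, and implied constants may depend on $m$ and $\varepsilon$. By Theorem 1, $M$ is bounded away from zero, so $L\to\infty$.

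Put $D=\lfloor L/(8\ln K)\rfloor$. Then $M=o(D)$, and hypercontractivity gives
$$\|\psi^{\le D}\|^2\le\tau^{-1/8}(\mathbb E|\psi|)^{3/2}\qquad\text{whenever }|\psi|\le1.\tag{19}$$

**Step 1: the low-degree part of $f$ comes from a flow.** Take the menus of Lemma 3.1. By (19),
$$\sum_{|S|\le D}W_S=O(\tau^{3/8}M)=o(1).$$
Let $\mathcal I=\{i:V_i>\sqrt\tau\}$. Then $|\mathcal I|=O(M/\sqrt\tau)$, so $\sum_{i\in\mathcal I}\delta_i=O(M\sqrt\tau)=o(1)$.

Apply (7) to each $i\in S\cap\mathcal I$. If $|S\cap\mathcal I|\ge2$, take $j$ to be the cyclic successor of $i$ in $S\cap\mathcal I$. Otherwise average over $j\in S\setminus i$. This gives
$$\sum_{i\in\mathcal I}V_i=O\Big(\sum_{i\in\mathcal I}\delta_i+\sum_{|S|\ge2}\frac{W_S}{|S|-1}\Big)=o(1)+O(M/D)=o(1).$$
In particular $\max_i(\delta_i+2V_i)\to0$, so the dictatorship alternative in Lemma 3.2 is eventually excluded. We obtain binary menus with
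$$\sum_i\tilde\delta_i=O(M),\qquad\sum_{i\in\mathcal I}\tilde\delta_i=o(1),\qquad\max_{i\notin\mathcal I}\tilde\delta_i=O(\sqrt\tau).$$
Let $\tilde W_S$ be the quantity $W_S$ for these menus. Using (19) for $i\notin\mathcal I$, we get $\sum_{|S|\le D}\tilde W_S=o(1)+O(\tau^{1/8}M)=o(1)$. By (8), there is a flow $g$ with
$$\Big\|f_a^{\le D}-p_a-\sum_bg_{ab}^{\le D}\Big\|=o(1),\qquad\|g_{ab}^{\le D}\|=O(1).$$

**Step 2: averaging over a small set of voters.** Include each voter in $J$ independently with probability $\alpha=(ML)^{-1/2}$. Then $\alpha M\to0$ and $\alpha D\to\infty$. Put $w=\mathbb E_Jf$.

Over the choice of $J$, the expectation of $\sum_{i\in J}\tilde\delta_i$ is $O(\alpha M)$, and that of $\|w-w^{\le D}\|^2$ is at most $(1-\alpha)^D$. Fix $J$ for which both quantities are $o(1)$. The flow $\gamma_{ab}=\mathbb E_Jg_{ab}^{\le D}$ is bounded in $L^2$, and
$$\Big\|w_a-p_a-\sum_b\gamma_{ab}\Big\|=o(1).\tag{20}$$

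Fixing the voters outside $J$ gives a rule with winning probabilities $w_a$. This rule inherits binary menus, whose average cost is $o(1)$. Among any three alternatives, at least two differ from its chosen most frequent winner. So Proposition 4.2 and (14) give
$$\mathbb E[w_aw_bw_c]=o(1)\qquad\text{for distinct }a,b,c.\tag{21}$$

**Step 3: detecting when $J$ is pivotal between two alternatives.** Fix $b<c$. Consider the involution of $\Omega$ that exchanges $b$ and $c$ when they are adjacent and otherwise does nothing. Let $Q^{bc}$ be the orthogonal projection that averages over this involution. Let $Q=Q_J^{bc}$ apply it to every voter in $J$.

For $a\ne b,c$, the function $1[\operatorname{top}_H=a]$ is invariant under the involution. By (1),
$$\|f_a-Qf_a\|^2\le\sum_{i\in J}\tilde\delta_i=o(1).\tag{22}$$
Put $u_b=\mathbb E_J[(f_b-Qf_b)^2]$, and define $u_c$ likewise. Then $0\le u_b\le w_b$ and $0\le u_c\le w_c$. Since $\sum_af_a=1$, (22) implies $\|u_b-u_c\|=o(1)$. By (21),
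$$\mathbb E[u_bw_a]\le\mathbb E\sqrt{w_aw_bw_c}+o(1)=o(1)\qquad(a\ne b,c).$$

For $j\notin J$, define $u_b^j$ by replacing $f_b$ with $f_b^j$ in the definition of $u_b$, using the original menus. Then $\Pi_b^j$ fixes $u_b^j$, and $\mathbb E|u_b-u_b^j|\le4\delta_j$. By (1) and (19),
$$\|(I-\Pi_b)u_b^{\le D}\|^2\le\sum_{j\notin J}\|(u_b-u_b^j)^{\le D}\|^2=O(\tau^{3/8}M)=o(1).$$
The same holds for $c$. Put $U_{bc}=\Pi_{bc}u_b$. From (3) and $\|u_b-u_c\|=o(1)$ we get $\|(U_{bc}-u_b)^{\le D}\|=o(1)$. Since $\|w-w^{\le D}\|=o(1)$, it follows that
$$\mathbb E[U_{bc}w_a]=o(1)\qquad(a\ne b,c).\tag{23}$$
Here $U_{bc}$ takes values in $[0,1]$ and depends only on $x^{bc}$.

**Step 4: passing to a limit.** Pass to a subsequence along which the $p_a$ and the joint law of $(w,(\gamma_{ab}),(U_{bc}))$ converge. Mark the limits by bars. By (20) and (23), almost surely
$$0\le\bar w_a=\bar p_a+\sum_b\bar\gamma_{ab},\qquad\bar U_{bc}\,\bar w_a=0\quad(a\ne b,c).$$
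Also $\mathbb E\bar w_a=\bar p_a$. By nontriviality, at least three of the $\bar p_a$ are positive.

We claim that each of the pairs
$$(\bar\gamma_{ad},\ \bar w_a-\bar\gamma_{ad}),\qquad(\bar\gamma_{ad},\ \bar U_{bc})\quad(a\ne b,c)\tag{24}$$
has *product support*, meaning that its support is the product of the supports of its coordinates.

Let $z=x^{ad}$, and let $y$ be either $(x^{ad'})_{d'\ne a,d}$ or $x^{bc}$. In both cases $|\mathbb E[z_i\mid y_i]|\le\rho:=1-2/m$. We may therefore generate $z$ from $y$ in two stages. First draw signs $z_i'$ with conditional means $\mathbb E[z_i\mid y_i]/\rho$. Then let $z$ be a $\rho$-correlated copy of $z'$. Reverse hypercontractivity, applied to $1_A(z)$ and $\mathbb P(y\in B\mid z')$, gives
$$\mathbb P(z\in A,\ y\in B)\ge\big(\mathbb P(z\in A)\,\mathbb P(y\in B)\big)^{m/2}.$$
Each pair in (24) is a limit in law of a function of $z$ and a function of $y$. Apply this bound to closed neighbourhoods of support points. The portmanteau theorem then proves the claim.

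**Step 5: the contradiction.** Suppose $\mathbb P(\bar U_{bc}>0)>0$ for some pair. Choose $a\ne b,c$ with $\bar p_a>0$, and let $d\ne a$.

The first pair in (24) has product support and a nonnegative sum. So $\bar\gamma_{ad}$ equals the minimum of its support almost surely on $\{\bar w_a=0\}$, and hence on $\{\bar U_{bc}>0\}$. Product support of the second pair now forces $\bar\gamma_{ad}$ to be constant. This holds for every $d$, so $\bar w_a=\bar p_a>0$ almost surely. That contradicts $\bar U_{bc}\bar w_a=0$.

Thus $\mathbb EU_{bc}\to0$ for all pairs, and by Step 3, $\|f-Q_J^{bc}f\|\to0$. Adjacent exchanges connect $\Omega$, so the product of all the $Q^{bc}$ has norm less than $1$ on the mean-zero functions of one voter. The tensorized form of (2) gives $\|f-w\|\to0$. Hence every $\bar w_a$ is $\{0,1\}$-valued.

Since three of the $\bar p_a$ are positive, $\bar w$ is not constant, so some $\bar\gamma_{ab}$ is not constant. Two sets of reals with at least two elements each have at least three distinct sums. By (24), both $\bar w_a-\bar\gamma_{ab}$ and $\bar w_b-\bar\gamma_{ba}$ must therefore be constant. Their sum $\bar w_a+\bar w_b$ is then constant. It equals $1$, because $\bar w_a$ is not constant. So $\bar p_a+\bar p_b=1$, a contradiction. ∎

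## 7. Anonymous rules and adjacent exchanges

**Proof of Theorem 4.** Implied constants depend on $m$ and $\varepsilon$. The Gibbard–Satterthwaite theorem handles bounded $n$, so let $n$ be large.

View $F$ as a function of the histogram $N\in\mathbb Z^\Omega$ of the votes. Let $\mathcal B_R$ be the set of histograms with $\max_\sigma|N_\sigma-n/m!|\le R\sqrt n$, and put $V=n^{(m!-1)/2}$. For fixed $R$, Stirling's formula shows that every histogram in $\mathcal B_R$ has probability $\Theta(1/V)$.

Three alternatives each win with probability at least $\varepsilon/m$. For a large constant $R$, each of them therefore wins at $\Omega(V)$ points of $\mathcal B_R$. There are only $O(V)$ differences between points of $\mathcal B_R$. By pigeonhole, there are differences $u,u'$ and a set $\mathcal X\subseteq\mathcal B_R$ of size $\Omega(V)$ such that
$$F(N),\quad F(N+u),\quad F(N+u')$$
are distinct for every $N\in\mathcal X$.

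Write each of $u,u'$ as a sum of at most $m!$ vectors $\ell(\mathbf e_{\sigma'}-\mathbf e_\sigma)$ with integers $0\le\ell\le2R\sqrt n$. For each summand create *two* blocs, each of weight $\ell$ and initial ranking $\sigma$. Denote the weights and initial rankings of these $O(1)$ blocs by $\ell_j$ and $\sigma_j$. For $N\in\mathcal X$, define a rule whose voters are the blocs:
$$F_N(y)=F\Big(N+\sum_j\ell_j(\mathbf e_{y_j}-\mathbf e_{\sigma_j})\Big).$$
All the arguments lie in $\mathcal B_{R'}$ for a constant $R'$.

The rule $F_N$ takes at least three values. It is not a dictatorship, because every bloc has an interchangeable twin. By Gibbard–Satterthwaite, some bloc with true ranking $\sigma$ gains by reporting some $\sigma'$. Change its votes one at a time. Some step strictly improves the outcome according to $\sigma$. This gives a histogram $N^*\in\mathcal B_{R'}$ at which a single voter of type $\sigma$ gains by reporting $\sigma'$.

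The difference $N^*-N$ lies in a set of size $O(\sqrt n)$ that does not depend on $N$. So there are $\Omega(V/\sqrt n)$ such histograms, of total probability $\Omega(n^{-1/2})$. Given one of them, voter $i$ has type $\sigma$ and draws the report $\sigma'$ with probability $\Omega(1)$. ∎

**Proof of Corollary 5.** Let $A_i$ be the probability that voter $i$ can gain by an adjacent exchange. By Theorem 1 it suffices to show $M_i\le m^3A_i$. We use equivariant canonical paths, as in [IKM].

Fix $x_{-i}$ and let $\phi=F(\cdot,x_{-i})$. Call a ranking *bad* if it admits a profitable adjacent exchange. An adjacent exchange between two rankings that are not bad preserves the winner unless it lowers that winner.

Given $(\sigma,\sigma',b)$, form a path from $\sigma'$ to $\sigma$ in three stages:

1. Raise $b$ to the top.
2. Bubble-sort the other alternatives into their order in $\sigma$.
3. Lower $b$ to its position in $\sigma$.

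The path has at most $m^2$ vertices.

Suppose $\phi(\sigma')=b\succ_\sigma\phi(\sigma)$ and no vertex is bad. Then the first two stages preserve the winner $b$. The third stage, read backwards, preserves the winner $\phi(\sigma)$. This is a contradiction.

The construction commutes with relabelling the alternatives. So for uniform $(\sigma,\sigma',b)$, every ranking has the same expected number of visits, which is at most $m^2/m!$. Hence $M(\phi)/m\le m^2\,\mathbb P(\text{bad})$. Average over $x_{-i}$. ∎

## 8. Sharpness

Let $h,h'$ be increasing Boolean functions of two disjoint groups of voters. Define
$$F(x)=\begin{cases}b&\text{if }h(x^{ba})=1,\\c&\text{if }h(x^{ba})=0\text{ and }h'(x^{ca})=1,\\a&\text{otherwise.}\end{cases}$$
A voter can gain only if she is pivotal for $h$ and $h'=1$.

**Theorem 1(a).** Let $h,h'$ be conjunctions of $k\ge3$ votes each, and put $t=2^{-k}$. Then $M(F)\le2kt^2$. Each of $a,b,c$ wins with probability at least $t/2$. Given any single vote, $a$ still wins with probability more than $1/2$, so $F$ is at least $t$-far from every function of one voter. Thus $F$ is $\varepsilon$-nontrivial for $\varepsilon=t/2$, and $M(F)=O(\varepsilon^2\ln(1/\varepsilon))$.

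**Theorem 3.** Let $h,h'$ be Ben-Or–Linial tribes functions [O, §4.2] on the two halves of the electorate. They have means $1/2+o(1)$ and influences $O(\ln n/n)$. For large $n$, the rule $F$ is $\frac15$-nontrivial and $\max_iM_i=O(\ln n/n)$.

**Theorem 1(b).** Elect the first choice of voter 1, unless voters $2,\dots,k+1$ all prefer her second choice to it. In that case elect her second choice. This rule is neutral, only voter 1 can manipulate it, and $M\le2^{-k}$.

Its distance from $\operatorname{top}_{[m]}(x_1)$ is $2^{-k}$, and every other strategyproof rule is at least $1/m$ away from that dictatorship. So for $2^{-k}\le1/(2m)$, its distance from strategyproofness is $\varepsilon=2^{-k}$, and $M\le\varepsilon$.

**Theorem 4.** Plurality with a fixed tie-breaking order is anonymous, is $\frac14$-nontrivial for large $n$, and has $M_i=O_m(n^{-1/2})$.
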